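# Positive proportions for prime counts in short intervals and for ratios of consecutive prime gaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\lambda>0$ and every integer $m\ge0$, a positive proportion of the intervals $[n,n+\lambda\log n]$ contain exactly $m$ primes. We also prove that the ratios of consecutive prime gaps are dense in $(0,\infty)$, and that every open interval contains a positive proportion of them. Both results are unconditional. They rest on the method of Goldston, Pintz and Yıldırım for removing sieve weights.

## 1. Introduction

Let $p_n$ be the $n$th prime and $d_n=p_{n+1}-p_n$. Goldston, Pintz and Yıldırım [GPY] proved that, for every $\eta>0$, a positive proportion of gaps satisfy $d_n\le\eta\log p_n$. Their key idea is that sieve weights live essentially on almost primes. A suitable weight, summed over all tuples in an interval of length $\asymp\log x$, therefore has bounded normalized second moment. Cauchy's inequality then removes it at the cost of a constant. We apply this idea to two other problems.

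### Intervals with a given number of primes

The integers $n$ for which $[n,n+\lambda\log n]$ contains exactly $m$ primes are conjectured to have density $e^{-\lambda}\lambda^m/m!$. Gallagher [G] deduced this from a uniform prime tuples conjecture.

Unconditionally, Freiberg [F] found at least $x^{1-o(1)}$ such $n\le x$, for all $\lambda$ and $m$. Mastrostefano [Mas] obtained a positive proportion when $\lambda$ is sufficiently small in terms of $m$. Sono [S] recently made this explicit for large $m$, in the range $\lambda\ll k^{-4}(\log k)^{-2}$ with $k=\lfloor e^{245m}\rfloor$. We remove the restriction on $\lambda$.

**Theorem 1.** *For every real $\lambda>0$ and every integer $m\ge0$, the set of $n$ such that $[n,n+\lambda\log n]$ contains exactly $m$ primes has positive lower density.*

### Ratios of consecutive gaps

Erdős [E1] proved in 1948 that, for some $c>0$, each of the inequalities $d_{n+1}/d_n>1+c$ and $d_{n+1}/d_n<1-c$ holds for a positive proportion of $n$. He conjectured [E2] that $0$ and $\infty$ are limit points of $d_{n+1}/d_n$, and Pintz [P1, P2] proved this. The prime tuples conjecture predicts that every positive number is a limit point. To our knowledge this was not known for any specified number in $(0,\infty)$, not even $1$.

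Write
$$\mathbf d_n=\Big(\frac{d_n}{\log p_n},\frac{d_{n+1}}{\log p_n}\Big),$$
and let $\mathcal L_2$ be the set of limit points of $\mathbf d_n$ in $[0,\infty)^2$. Hildebrand and Maier [HM] showed that $\mathcal L_2$ has positive measure. Banks, Freiberg and Maynard [BFM] showed that it meets certain finite sets of difference vectors. In one dimension, the set of limit points of $d_n/\log p_n$ contains an interval $[0,c]$ (Pintz [P1]). It also has bounded gaps, and measure at least $T/3$ in every $[0,T]$ (Merikoski [Me]).

All squares below are closed and have sides parallel to the axes.

**Theorem 2.** *Let $U\subset(0,\infty)^2$ be open. Suppose that $(0,0)$ lies in the closure of $U$, or that $U$ contains arbitrarily large squares. Then there is a compact set $U_0\subset U$ such that $\{n:\mathbf d_n\in U_0\}$ has positive lower density.*

**Corollary 3.**

(a) *For any $0\le\alpha<\beta$, the set of $n$ with $\alpha<d_{n+1}/d_n<\beta$ has positive lower density. In particular, every point of $[0,\infty]$ is a limit point of $d_{n+1}/d_n$.*

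(b) *There are ineffective constants $c,C>0$ such that $\mathcal L_2$ contains $[0,c]^2$ and meets every square of side $C$ in $(0,\infty)^2$.*

*Proof.* For (a), take $U=\{(u,v)\in(0,\infty)^2:\alpha<v/u<\beta\}$. For (b), take $U=(0,\infty)^2\setminus\mathcal L_2$. A compact subset of $U$ contains $\mathbf d_n$ for only finitely many $n$. So both hypotheses of Theorem 2 fail for $U$. Since $\mathcal L_2$ is closed, (b) follows. ∎

### Chains of large gaps

Maier [Mai], and later Ford, Maynard and Tao [FMT], constructed chains of large gaps. Their constructions do not give a positive proportion.

**Theorem 4.** *For every $C>0$ and $m\ge1$, the set of $n$ with $\min(d_n,\dots,d_{n+m-1})>C\log p_n$ has positive lower density.*

Our lower bounds for these densities are very small. We do not prove the Poisson law, nor Erdős's conjecture that $d_n/\log p_n$ is dense in $(0,\infty)$.

### The main proposition

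Throughout, $x$ is a large integer, $L=\log x$, and $\mathbb E$ is the average over integers $x<n\le2x$. We write $1_{\mathcal P}$ for the indicator function of the primes. All three theorems come from the following statement, which lets us prescribe the weighted mean number of primes in finitely many intervals at once.

**Proposition 5.** *Let $J_1,\dots,J_q\subset(0,T]$ be disjoint intervals of positive length. Let $\mu_1,\dots,\mu_q\ge0$ and $\varepsilon>0$. Put*
$$N_i(n)=\#\{h\in\mathbb Z:\ h/L\in J_i,\ n+h\text{ prime}\}.$$
*There is a constant $K$ such that, for every sufficiently large $x$, there is a weight $w(n)\ge0$ with*
$$\mathbb E\,w=1,\qquad \mathbb E\,w^2\le K,\tag{1}$$
$$|\mathbb E\,wN_i-\mu_i|\le\varepsilon,\qquad \mathbb E\,wN_i(N_j-1_{i=j})\le400\mu_i\mu_j+\varepsilon\qquad(1\le i,j\le q).\tag{2}$$

Write $\mathbb P_w(E)=\mathbb E\,w1_E$. As in [GPY], Cauchy's inequality removes the weight:
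$$\#E\ge K^{-1}\,\mathbb P_w(E)^2\,x\qquad\text{for every }E\subset(x,2x]\cap\mathbb Z.\tag{3}$$

**Sources of ideas.** We use the multidimensional divisor sums of Maynard [May] and Tao, evaluated by the Fourier method of [GT, Po]. The use of an upper bound for prime pairs to isolate single primes comes from [BFM]. Sliding an interval across a cluster comes from [F, Mas]. Widely separated scales appear in [P1], and the recursion in Section 5 is reminiscent of Zykov's graphs of large chromatic number.

We also recall a 2026 announcement by OpenAI that single gaps $d_n>C\log p_n$ have positive lower density, using cancellation between divisor sums of adjacent dimensions. We have not been able to verify that reference, and no proof below relies on it. The same cancellation operates here when $\mu_i=0$. We therefore claim no priority for that device, for the case $m=0$ of Theorem 1, or for the case $m=1$ of Theorem 4.

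Besides classical prime number estimates, our only external input is the Bombieri–Vinogradov theorem. We use it in the following standard form: for fixed $\sigma<1/2$ and $A,B\ge1$,
$$\sum_{Q\le x^\sigma}\mu^2(Q)B^{\omega(Q)}\max_{(b,Q)=1}\Big|\pi(x;Q,b)-\frac{\pi(x)}{\varphi(Q)}\Big|\ll xL^{-A}.\tag{4}$$
This follows from the unweighted form by Cauchy's inequality and the trivial bound for each error term.

## 2. Correlations of divisor sums

For a set $H$ of $k$ integers, let $\nu_p(H)$ be the number of classes it occupies modulo $p$. Its singular series is
$$\mathfrak S(H)=\prod_p\mathfrak s_p(H),\qquad \mathfrak s_p(H)=\Big(1-\frac{\nu_p(H)}p\Big)\Big(1-\frac1p\Big)^{-k},$$
with $\mathfrak S(\emptyset)=1$. We need Gallagher's mean value theorem [G] for boxes.

**Lemma 6.** *For fixed bounded intervals $I_1,\dots,I_k$,*
$$\sum_{\substack{h_v/L\in I_v\ (1\le v\le k)\\ h_1,\dots,h_k\ \mathrm{distinct}}}\mathfrak S(\{h_1,\dots,h_k\})=\Big(\prod_v|I_v|+o(1)\Big)L^k.$$

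*Proof.* We may assume $k\ge2$. Fix a large $y$ and write $\mathfrak S=\mathfrak S_yR_y$, where $\mathfrak S_y$ is the product over $p\le y$. The formula for $\mathfrak S_y$ defines a periodic function on $\mathbb Z^k$, with $0\le\mathfrak S_y\ll(\log y)^k$. Its mean is $1$ by the Chinese remainder theorem, since $1-\nu_p/p$ has mean $(1-1/p)^k$. Only $O(L^{k-1})$ tuples have a repeated entry, so the lemma holds with $\mathfrak S_y$ in place of $\mathfrak S$.

For $p>y$ we have $\mathfrak s_p=1+(k-\nu_p)/p+O(p^{-2})$, and $\nu_p=k$ unless $p$ divides some $h_u-h_v$. Hence, for a suitable $C=C(k)$,
$$|R_y-1|\ll\frac1y+\sum_{u<v}\big(\Phi(|h_u-h_v|)-1\big),\qquad \Phi(a)=\prod_{p\mid a,\ p>y}\Big(1+\frac Cp\Big).$$
Expanding the product gives
$$\sum_{1\le a\le Y}(\Phi(a)-1)\le Y\Big(\prod_{p>y}(1+Cp^{-2})-1\Big)\ll Y/y.$$
Replacing $\mathfrak S_y$ by $\mathfrak S$ therefore changes the sum by $O(L^k(\log y)^k/y)$. Let $x\to\infty$ and then $y\to\infty$. ∎

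The next lemma is the form in which we use the almost-prime principle of [GPY]. Each distinct shift costs one factor $1/L$, however many divisor variables are attached to it.

Fix $k\ge0$ and multiplicities $e_1,\dots,e_k\ge1$. Fix a smooth compactly supported function $G$ of real variables $t_{vj}$, where $1\le v\le k$ and $1\le j\le e_v$. Suppose that $G(t)=0$ whenever all $t_{vj}\ge0$ and $\sum t_{vj}>\sigma$. Fourier inversion, applied to $e^{\sum t_{vj}}G(t)$, gives
$$G(t)=\int\widehat G(\xi)\,e^{-\sum z_{vj}t_{vj}}\,d\xi,\qquad z_{vj}=1+\mathrm i\xi_{vj},\tag{5}$$
where $\widehat G$ decays faster than any power. For nonempty $B\subset\{1,\dots,e_v\}$ put $z_{vB}=\sum_{j\in B}z_{vj}$. Define
$$\kappa(z)=\prod_{v=1}^k\prod_{B\ne\emptyset}z_{vB}^{-(-1)^{|B|}},\qquad c(G)=\int\widehat G(\xi)\kappa(z)\,d\xi.$$
Since $\operatorname{Re}z_{vB}\ge1$, the function $\kappa$ grows at most polynomially, so the integral converges absolutely.

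**Lemma 7.** *Let $h_0,h_1,\dots,h_k\in[1,TL]$ be distinct integers, let $H=\{h_1,\dots,h_k\}$, and put*
$$\Sigma(n)=\sum_{d_{vj}\mid n+h_v}\ \prod_{v,j}\mu(d_{vj})\;G\Big(\Big(\frac{\log d_{vj}}L\Big)_{v,j}\Big).$$
*Uniformly in the shifts:*

(a) *if $\sigma<1$, then $\mathbb E\,\Sigma=L^{-k}\big(c(G)\mathfrak S(H)+o(1)\big)$;*

(b) *if $\sigma<1/2$, then $\mathbb E\,1_{\mathcal P}(n+h_0)\Sigma(n)=L^{-k-1}\big(c(G)\mathfrak S(H\cup\{h_0\})+o(1)\big)$.*

*Proof.* Only tuples $d$ of squarefree integers with $\prod d_{vj}\le x^\sigma$ contribute. There are at most $x^\sigma L^{O(1)}$ of them. For each one, the divisibility conditions are either inconsistent or define a single class $b$ modulo $Q=\operatorname{lcm}(d_{vj})$.

In case (a), put $\delta(d)=1/Q$ if the conditions are consistent. In case (b), put $\delta(d)=1/\varphi(Q)$ if they are consistent and $(b+h_0,Q)=1$. Otherwise put $\delta(d)=0$. Let
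$$\mathcal M=\sum_d\delta(d)\prod_{v,j}\mu(d_{vj})\;G\big((\log d_{vj}/L)_{v,j}\big).$$
The average in (a) is $\mathcal M+O(x^{\sigma-1}L^{O(1)})$. The average in (b) is
$$\frac{\pi(2x)-\pi(x)}x\,\mathcal M+O(L^{-k-2}).$$
This follows from (4), because each $Q$ arises from at most $2^{(e_1+\dots+e_k)\omega(Q)}$ tuples, and shifting $(x,2x]$ by $h_0$ changes each count by $O(L)$. The factor in front of $\mathcal M$ is $L^{-1}(1+O(1/L))$.

Write $\mathfrak S=\prod\mathfrak s_p$ for the singular series of $H$ in case (a), and of $H\cup\{h_0\}$ in case (b). Always $\mathfrak s_p=1+O(1/p)$, and $\mathfrak s_p=1+O(p^{-2})$ for $p>TL$. So $\mathfrak S\ll(\log L)^{O(1)}$. It now suffices to show that $\mathcal M=L^{-k}(c(G)\mathfrak S+o(1))$.

Insert (5). By the Chinese remainder theorem,
$$\mathcal M=\int\widehat G(\xi)\prod_pE_p\,d\xi,$$
where
$$E_p=\operatorname*{avg}_b\prod_{\substack{1\le v\le k\\ p\mid b+h_v}}u_v(p),\qquad u_v(p)=\prod_{j=1}^{e_v}\big(1-p^{-z_{vj}/L}\big).$$
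Here $b$ runs over all classes modulo $p$ in case (a), and over the classes $b\not\equiv-h_0$ in case (b). The underlying Dirichlet series is bounded absolutely by $\prod_p(1+O(p^{-1-1/L}))\ll L^{O(1)}$. This justifies the interchange of sum and integral. It also lets us restrict to $|\xi|\le L^{1/2}$, with an error smaller than any power of $1/L$.

In that range we compare $E_p$ with
$$Y_p=\prod_{v}\prod_{B\neq\emptyset}\big(1-p^{-1-z_{vB}/L}\big)^{-(-1)^{|B|}}.$$
Since $\zeta(1+s)=s^{-1}(1+O(|s|))$ near $s=0$, and $\sum_{B\ne\emptyset}(-1)^{|B|}=-1$ for each $v$,
$$\prod_pY_p=L^{-k}\kappa(z)\big(1+O(L^{-1/2})\big).$$

If $p>TL$, the shifts are distinct modulo $p$. Then both $E_p$ and $Y_p$ equal $1+\sum_v(u_v(p)-1)/p+O(p^{-2})$. So $E_p/Y_p=1+O(p^{-2})$.

If $p\le TL$, then $u_v(p)\ll L^{-1/2}\log p$. Up to errors $O(L^{-1/2}(\log p)/p)$, we therefore have $Y_p=(1-1/p)^k$ and
$$E_p=1-\frac{\nu_p(H)}p\quad\text{in (a)},\qquad E_p=\frac{p-\nu_p(H\cup\{h_0\})}{p-1}\quad\text{in (b)}.$$
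In both cases $E_p/Y_p=\mathfrak s_p+O(L^{-1/2}(\log p)/p)$.

All these factors are $1+O(1/p)$, so telescoping the product gives
$$\prod_pE_p/Y_p=\mathfrak S+O\big(L^{-1/2}(\log L)^{O(1)}\big).$$
Thus $\prod_pE_p=L^{-k}\kappa(z)(\mathfrak S+O(L^{-1/3}))$. Integrate against $\widehat G$, and use its rapid decay to restore the range $|\xi|>L^{1/2}$. ∎

Fix $\tau=1/10$. For a finite set $S$ of integers in $[1,TL]$ and a real function $f\in C_c^\infty((0,\infty)^S)$, put
$$F(t)=\int_{u_h\ge t_h\ (h\in S)}f(u)\,du,\qquad D_f(n;S)=\sum_{d_h\mid n+h\ (h\in S)}\ \prod_{h\in S}\mu(d_h)\,F\Big(\Big(\frac{\log d_h}L\Big)_{h\in S}\Big).$$
For $S=\emptyset$, $f$ is a constant and $D_f=f$. We say that $f$ has *level* $\sigma$ if it is supported in $\sum t_h\le\sigma$. In that case $F(t)=0$ when $t\ge0$ and $\sum t_h>\sigma$.

**Lemma 8 (orthogonality).** *Let $f,f'$ be fixed functions of level $3\tau$, with variables indexed by $S$ and $S'$ respectively. Put $k=|S\cup S'|$. Uniformly in the shifts,*
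$$\mathbb E\,D_f(n;S)D_{f'}(n;S')=L^{-k}\Big(1_{S=S'}\,\mathfrak S(S)\int ff'+o(1)\Big).\tag{6}$$
*If both functions have level $\tau$, and $h\in[1,TL]$ is an integer outside $S\cup S'$, then*
$$\mathbb E\,1_{\mathcal P}(n+h)D_f(n;S)D_{f'}(n;S')=L^{-k-1}\Big(1_{S=S'}\,\mathfrak S(S\cup\{h\})\int ff'+o(1)\Big).\tag{7}$$

*Proof.* Let $F,F'$ correspond to $f,f'$. Make them compactly supported by cutting them off smoothly where some coordinate is below $-1$. Apply Lemma 7 to $G(t,t')=F(t)F'(t')$, with $\sigma=6\tau$ for (6) and $\sigma=2\tau$ for (7). Here
$$\kappa=\prod_{h\in S}z_h\prod_{h\in S'}z'_h\prod_{h\in S\cap S'}\frac1{z_h+z_h'}.$$
Differentiating (5) once in each variable gives $f(t)=\int\widehat F(\xi)\prod_{h\in S}z_he^{-z_ht_h}\,d\xi$ for $t\ge0$, and likewise for $f'$. Since $1/(z+z')=\int_0^\infty e^{-(z+z')t}dt$, we obtain
$$c(G)=\int_{(0,\infty)^{S\cap S'}}f(t,0)f'(t,0)\,dt,$$
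where the coordinates outside $S\cap S'$ are set to zero. Both functions vanish when any coordinate is zero. Hence $c(G)=1_{S=S'}\int ff'$. ∎

## 3. Proof of Proposition 5

Let $\Omega_i=\{h\in\mathbb Z:h/L\in J_i\}$ and $\Omega=\bigcup_i\Omega_i$. Put
$$a_i=\sqrt{\mu_i/|J_i|}-1,\qquad A=\sum_ia_i^2|J_i|,\qquad a(S)=\prod_ia_i^{|S\cap\Omega_i|}.$$

The weight will be the square of a truncation of $\prod_i\prod_{h\in\Omega_i}(1+a_iD_g(n;\{h\}))$, where $\int g=1$. A prime $n+h$ with $h\in\Omega_i$ contributes the factor $1+a_i$ to this product. We shall choose $g$ so that truncation to level $\tau$ has little effect.

### 3.1. Moments

A *profile* is a sequence $f=(f_r)_{r\ge0}$ in which $f_0\in\mathbb R$, each $f_r\in C_c^\infty((0,\infty)^r)$ is real, symmetric and of level $\tau$, and $f_r=0$ for all large $r$. For $B\subset\Omega$ put
$$Z_f^B(n)=\sum_{S\subset\Omega\setminus B}a(S)\,D_{f_{|S|}}(n;S),\qquad Z_f=Z_f^\emptyset,\qquad \|f\|^2=\sum_{r\ge0}\frac{A^r}{r!}\int f_r^2.$$

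**Lemma 9.** *For a fixed profile $f$, as $x\to\infty$,*
$$\mathbb E\,Z_f^2=\|f\|^2+o(1),\tag{8}$$
$$\sum_{h\in\Omega_i}\mathbb E\,1_{\mathcal P}(n+h)\,Z_f^{\{h\}}(n)^2=|J_i|\,\|f\|^2+o(1),\tag{9}$$
$$\sum_{\substack{h\in\Omega_i,\ h'\in\Omega_j\\h\ne h'}}\mathbb E\,1_{\mathcal P}(n+h)1_{\mathcal P}(n+h')\,Z_f^{\{h,h'\}}(n)^2\le400|J_i||J_j|\,\|f\|^2+o(1),\tag{10}$$
$$\mathbb E\,Z_f^4=O(1).\tag{11}$$

*Proof.* The sets $S$ that contribute have bounded size. So the coefficients $a(S)$ are bounded, and only finitely many functions and overlap patterns occur below. All error terms are therefore uniform.

For (8), expand the square and use (6). There are $O(L^k)$ pairs $(S,S')$ with $|S\cup S'|=k$, so the errors total $o(1)$. By Lemma 6, the diagonal terms with $|S|=r$ give
$$L^{-r}\sum_{|S|=r}a(S)^2\mathfrak S(S)\int f_r^2=\frac{A^r}{r!}\int f_r^2+o(1).$$

For (9), use (7) in the same way. There are $O(L^{k+1})$ triples $(h,S,S')$ with $|S\cup S'|=k$, so the errors again total $o(1)$. Lemma 6 in $r+1$ variables supplies the extra factor $|J_i|$.

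For (10), fix $\psi\in C_c^\infty((0,\tau))$ with $\int\psi=1$ and $\int\psi^2\le2/\tau=20$. If $n+h$ is prime, only the divisor $1$ contributes to $D_\psi(n;\{h\})$, so this sum equals $1$. Each term on the left of (10) is therefore at most
$$\mathbb E\Big(\sum_{S\subset\Omega\setminus\{h,h'\}}a(S)\,D_{f_{|S|}\otimes\psi\otimes\psi}\big(n;S\cup\{h,h'\}\big)\Big)^2,$$
where the two copies of $\psi$ are attached to $h$ and $h'$. These functions have level $3\tau$. Expand, apply (6), and sum over $h,h'$ using Lemma 6 in $r+2$ variables. The result is $(\int\psi^2)^2|J_i||J_j|\,\|f\|^2+o(1)$.

For (11), expand the fourth power. Consider a quadruple $(S_1,\dots,S_4)$ whose union $H$ has $k$ elements. By Lemma 7(a), with $\sigma=4\tau$ and multiplicities at most $4$, it contributes $O(L^{-k}(\mathfrak S(H)+1))$. Each $H$ arises from $O(1)$ quadruples. Lemma 6 bounds the total by $O(1)$. ∎

### 3.2. The effect of a prime

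For a profile $f$, define a new profile $\mathcal If$ by
$$(\mathcal If)_r(t_1,\dots,t_r)=\int_0^\infty f_{r+1}(t_1,\dots,t_r,u)\,du.$$
Suppose that $h\in\Omega_i$ and $n+h$ is prime. Since $n+h>x$, only $d_h=1$ contributes to a divisor sum involving $h$. Thus, for $h\notin S$ and $|S|=r$,
$$D_{f_{r+1}}(n;S\cup\{h\})=D_{(\mathcal If)_r}(n;S).$$
Pairing the terms $S$ and $S\cup\{h\}$ gives
$$Z_f(n)=Z^{\{h\}}_{(1+a_i\mathcal I)f}(n).\tag{12}$$
If $n+h'$ is also prime, where $h'\in\Omega_j\setminus\{h\}$, the same step gives
$$Z_f(n)=Z^{\{h,h'\}}_{(1+a_i\mathcal I)(1+a_j\mathcal I)f}(n).\tag{13}$$

### 3.3. Choice of the profile

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\tau/2]$ and to $0$ on $[\tau,\infty)$. Fix a nonnegative $\gamma\in C_c^\infty((1,2))$ with $\int\gamma=1$. For a large constant $M$, put
$$g(t)=\frac1{Mt}\,\gamma\Big(\frac{\log(1/t)}M\Big)\qquad(t>0).$$
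Then $g$ is supported in $(e^{-2M},e^{-M})\subset(0,\tau/8)$, and
$$\int g=1,\qquad\int t\,g(t)^2\,dt=\frac1M\int\gamma^2.\tag{14}$$
Let $f_0=1$ and
$$f_r(t)=\chi(t_1+\dots+t_r)\,g(t_1)\cdots g(t_r).$$
This is a profile, because $f_r=0$ once $re^{-2M}\ge\tau$.

For $l=0,1,2$ we have $(\mathcal I^lf)_r(t)=\chi_l(t_1+\dots+t_r)\,g(t_1)\cdots g(t_r)$, where
$$\chi_0=\chi,\qquad\chi_{l+1}(v)=\int\chi_l(v+u)g(u)\,du.$$
Each of $\chi_0,\chi_1,\chi_2$ takes values in $[0,1]$ and equals $1$ on $[0,\tau/4]$.

Put $W=\exp(A\int g^2)$, and define a probability measure $\mathfrak m$ on $[0,\infty)$ by
$$\int\phi\,d\mathfrak m=\frac1W\sum_{r\ge0}\frac{A^r}{r!}\int\phi(t_1+\dots+t_r)\,g(t_1)^2\cdots g(t_r)^2\,dt.$$
Its mean is $A\int tg(t)^2dt$, which is $O(1/M)$ by (14). Markov's inequality gives $\mathfrak m((\tau/4,\infty))=O(1/M)$. Consequently
$$\begin{aligned}
W^{-1}\|f\|^2&=\int\chi_0^2\,d\mathfrak m=1+O(1/M),\\
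W^{-1}\|(1+a_i\mathcal I)f\|^2&=\int(\chi_0+a_i\chi_1)^2\,d\mathfrak m=(1+a_i)^2+O(1/M),\\
W^{-1}\|(1+a_i\mathcal I)(1+a_j\mathcal I)f\|^2&=\int\big(\chi_0+(a_i+a_j)\chi_1+a_ia_j\chi_2\big)^2d\mathfrak m\\
&=(1+a_i)^2(1+a_j)^2+O(1/M).
\end{aligned}$$
These implied constants depend on the $J_i$ and $\mu_i$, but not on $M$.

Set $w=Z_f^2/\mathbb E Z_f^2$. For fixed large $M$, (8) and (11) give (1). Now combine (8)–(10), (12) and (13) with the identity $|J_i|(1+a_i)^2=\mu_i$. As $x\to\infty$, we obtain
$$\mathbb E\,wN_i=\mu_i+O(1/M)+o(1),$$
$$\mathbb E\,wN_i(N_j-1_{i=j})\le400\mu_i\mu_j+O(1/M)+o(1).$$
Choose $M$ large and then $x$ large. This proves (2), and hence Proposition 5. ∎

From now on we call $\mu_i$ the *mass* of $J_i$. For a given $n$, the *primes in $J_i$* are those counted by $N_i(n)$. By (2), an interval of mass zero contains a prime with $\mathbb P_w$-probability at most $\varepsilon$.

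## 4. Proofs of Theorems 1 and 4

**Lemma 10.** *For every integer $m\ge0$ there is an integer $s\ge1$ with the following property. For any fixed $\ell>0$ and $T\ge2s\ell$, there are $\gg x$ integers $n\in(x,2x]$ such that:*

- *the interval $(n,n+TL]$ contains at least $m+1$ primes;*
- *all of its primes lie in $(n,n+2s\ell L]$;*
- *any two of its primes are more than $\ell L$ apart.*

*Proof.* Put $\mu=2m+2$, $s=4\cdot10^7\mu^2$ and $\varepsilon=10^{-5}s^{-2}$. Give mass $\mu/s$ to each of the $s$ blocks $((2i-2)\ell,(2i-1)\ell]$, $1\le i\le s$. Give mass zero to the $s$ intervals forming the rest of $(0,T]$. Apply Proposition 5.

Let $N$ be the total number of primes in the blocks. By (2),
$$\mathbb E\,wN\ge\tfrac34\mu,\qquad\mathbb E\,wN^2\le400\mu^2+s^2\varepsilon+\mu+s\varepsilon\le402\mu^2.$$
Cauchy's inequality gives
$$\tfrac34\mu\le\tfrac12\mu+(402\mu^2)^{1/2}\,\mathbb P_w(N>\mu/2)^{1/2},$$
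so $\mathbb P_w(N>m+1)\ge1/6432$.

Again by (2), the probability that some block contains at least two primes is at most $400\mu^2/s+s\varepsilon\le2\cdot10^{-5}$. The probability that some interval of mass zero contains a prime is at most $s\varepsilon\le10^{-5}$. So all three properties hold with probability at least $1/6432-3\cdot10^{-5}>10^{-4}$. Apply (3). ∎

**Proof of Theorem 1.** Use Lemma 10 with $\ell=\lambda/(4s)$ and $T=3\lambda$. For each $n$ it supplies, let $q_0<q_1<\dots<q_m$ be the last $m+1$ primes in $(n,n+3\lambda L]$. They are all at most $n+\lambda L/2$.

Let $n'$ be any of the $\lfloor\ell L\rfloor$ integers in $(q_0,q_0+\ell L]$. Then $n<n'\le n+\lambda L$, and $n'<q_1$ if $m\ge1$. For large $x$ we also have
$$q_m<n'+\lambda\log n'\le n+3\lambda L.$$
So the primes in $[n',n'+\lambda\log n']$ are exactly $q_1,\dots,q_m$. When $m=0$, there are none.

We have found $\gg xL$ pairs $(n,n')$, and each $n'$ occurs in at most $\lambda L$ of them. Hence $\gg x$ integers $n'\le3x$ have the required property. This holds for every large $x$, so the lower density is positive. ∎

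**Proof of Theorem 4.** Use Lemma 10 with $\ell=C+1$ and $T=2s\ell$. Each $n$ it supplies gives $m+1$ consecutive primes in $(n,n+TL]$ whose gaps exceed $(C+1)L>C\log(3x)$. Each such string arises from at most $TL$ values of $n$. Thus for every large $x$ there are $\gg x/L\gg\pi(3x)$ such strings below $3x$. ∎

## 5. Proof of Theorem 2

Proposition 5 does not force primes into three specified intervals simultaneously. Instead we arrange many intervals in a binary tree. If the desired pattern is rare, the probability that a subtree contains a prime must grow by a fixed amount at each level. That is impossible in a deep tree.

**Step 1: separated scales.** Let $R=10^4$. We choose squares
$$Q_j=[\alpha_j-r_j,\alpha_j+r_j]\times[\beta_j-r_j,\beta_j+r_j]\subset U\qquad(1\le j\le R)$$
with $r_j>0$ and
$$r_{j+1}\ge2(\alpha_j+\beta_j)\qquad(1\le j<R).\tag{15}$$
If $U$ contains arbitrarily large squares, choose $Q_1,Q_2,\dots$ in that order. If $(0,0)$ lies in the closure of $U$, choose $Q_R,Q_{R-1},\dots$ in that order, each sufficiently close to the origin. Since $Q_j\subset(0,\infty)^2$, we have $\alpha_j,\beta_j>r_j$. In particular, the $r_j$ increase.

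**Step 2: the tree.** Define finite subsets of $\mathbb R$ by
$$X_0=\{0\},\qquad X_j=(X_{j-1}-\alpha_j)\cup\{0\}\cup(X_{j-1}+\beta_j).$$
We claim that
$$X_{j-1}\subset[-r_j/2,r_j/2]\qquad(1\le j\le R).\tag{16}$$
This is clear for $j=1$. If it holds for $j$, then $X_j\subset[-\alpha_j-\beta_j,\alpha_j+\beta_j]$, and (15) gives it for $j+1$.

It follows that the three parts of $X_j$ occur in the order written, more than $r_j/2$ apart. Hence $X_R$ has $2^{R+1}-1$ points, any two of which are more than $r_1/2$ apart.

Fix a translate $X$ of $X_R$ inside $(0,\infty)$, and call it the *node of level $R$*. A node $V=c+X_j$ of level $j\ge1$ has *centre* $c$ and two *children*
$$V^-=c-\alpha_j+X_{j-1},\qquad V^+=c+\beta_j+X_{j-1},$$
which are nodes of level $j-1$. By downward induction, every node consists of consecutive points of $X$.

**Step 3: the weight.** To each $v\in X$ attach the *block* $(v,v+r_1/4]$, with mass $1/800$. Give mass zero to each interval between two successive blocks. Fix $T$ so that all these intervals lie in $(0,T]$. Apply Proposition 5 with $\varepsilon=2^{-R-1}/8000$.

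Every integer $N\ge0$ satisfies $1_{N=1}\ge N-N(N-1)$. So, by (2), each block satisfies
$$\mathbb P_w(\text{the block contains exactly one prime})\ge\frac1{800}-\frac{400}{800^2}-2\varepsilon\ge\frac1{2000}.\tag{17}$$

Let $E_0$ be the event that some interval of mass zero contains a prime. Then $\mathbb P_w(E_0)\le1/8000$.

Let $E$ be the event that $(n,n+TL]$ contains three consecutive primes $p<p'<p''$ with
$$\Big(\frac{p'-p}L,\frac{p''-p'}L\Big)\in Q_1\cup\dots\cup Q_R.\tag{18}$$
We shall show that
$$\mathbb P_w(E)\ge1/8000.\tag{19}$$
Suppose not. Then the complement $\Gamma$ of $E\cup E_0$ has probability at least $1-1/4000$.

**Step 4: the increment.** For a node $V$, let $O_V$ be the event that some block attached to a point of $V$ contains a prime. If $V$ has level $j\ge1$, let $C_V$ be the event that the block at its centre contains exactly one prime.

We claim that on $\Gamma$ the three events $O_{V^-}$, $C_V$ and $O_{V^+}$ cannot all occur. Suppose they do. Let $p$ be the last prime in the blocks of $V^-$, let $p'$ be the unique prime in the central block, and let $p''$ be the first prime in the blocks of $V^+$.

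The node $V$ consists of consecutive points of $X$, and the intervals between blocks contain no primes. So $p,p',p''$ are consecutive primes. By (16),
$$\Big|\frac{p'-p}L-\alpha_j\Big|\le\frac{r_j}2+\frac{r_1}4\le r_j,\qquad\Big|\frac{p''-p'}L-\beta_j\Big|\le\frac{r_j}2+\frac{r_1}4\le r_j.$$
Thus $E$ occurs, which is impossible on $\Gamma$. This proves the claim.

Each of the three events implies $O_V$. Therefore, on $\Gamma$,
$$2\cdot1_{O_V}\ge1_{O_{V^-}}+1_{O_{V^+}}+1_{C_V}.\tag{20}$$
Let $\theta_j$ be the minimum of $\mathbb P_w(O_V\cap\Gamma)$ over the nodes $V$ of level $j$. By (17), $\mathbb P_w(C_V\cap\Gamma)\ge1/2000-1/4000=1/4000$. Taking weighted expectations of (20) over $\Gamma$ gives
$$\theta_j\ge\theta_{j-1}+\frac1{8000}\qquad(1\le j\le R).$$
Hence $\theta_R\ge10^4/8000>1$, a contradiction. This proves (19).

**Step 5: removing the weight.** By (3) and (19), the event $E$ holds for $\gg x$ integers $n\in(x,2x]$. A given triple of primes arises from at most $TL$ of them. So for every large $x$ there are $\gg x/L\gg\pi(3x)$ triples of consecutive primes in $(x,3x]$ satisfying (18).

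Let $U_0\subset U$ be a compact neighbourhood of $Q_1\cup\dots\cup Q_R$. If $p_i$ is the first prime of such a triple, then $\log p_i=L+O(1)$, so $\mathbf d_i\in U_0$ once $x$ is large. Hence $\{i:\mathbf d_i\in U_0\}$ has positive lower density. ∎
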